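\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}
\def\cM{\mathcal M}\def\cF{\mathcal F}\def\cI{\mathcal I}
\def\wh{\widehat}\def\ov{\overline}\def\p{\partial}\def\e{\epsilon}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\bf Bounding Levi-flat balls by spheres\\ with arbitrary complex points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bedford and Klingenberg proved that a generic two-sphere in the boundary of a strongly pseudoconvex domain in $\CC^2$ bounds a Levi-flat ball. We prove the counterpart of this theorem for real analytic spheres in all higher dimensions. A real analytic $2n$-sphere in a strongly pseudoconvex boundary in a Stein manifold of dimension $n+1\ge3$, subject to the necessary non-minimality condition at its CR points, bounds a unique real analytic Levi-flat ball, which is its hull of holomorphy. The complex points may be hyperbolic, degenerate or non-isolated. For $n\ge3$ we also solve the Levi-flat Plateau problem for such boundaries of arbitrary topology, allowing finitely many singular points. For simply connected boundaries, the Milnor numbers of these points are bounded sharply by the middle Betti number.
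\end{abstract}

\section{Introduction}

Let $\cM$ be a Stein manifold of complex dimension $n+1$, and let $M\subset\cM$ be a compact real submanifold of dimension $2n$. A point $p\in M$ is a \emph{complex point} if $T_pM$ is a complex hyperplane. Away from its complex points, $M$ is a generic CR submanifold of CR dimension $n-1$. The Levi-flat Plateau problem asks whether $M$ bounds a real hypersurface foliated by complex hypersurfaces.

For $n=1$ the problem goes back to Bishop \cite{Bis}, who distinguished elliptic from hyperbolic complex points. Bedford-Gaveau \cite{BG} filled spheres with two elliptic points. Bedford-Klingenberg \cite{BK} then showed that a generic sphere in a strongly pseudoconvex boundary in $\CC^2$ bounds a Levi-flat ball, however many hyperbolic points it has. (See also Kruzhilin \cite{Kr} and Eliashberg \cite{El}.)

For $n\ge2$ there is a local obstruction. The leaves of a filling cut $M$ in real hypersurfaces of CR dimension $n-1$. So $M$ has to be \emph{non-minimal} at each point that is not complex: a proper CR submanifold of CR dimension $n-1$ must pass through that point. Dolbeault-Tomassini-Zaitsev \cite{DTZ1,DTZ2} filled non-minimal manifolds with two elliptic points by a current, and proved regularity for graphs over convex domains. Fang-Huang-Yin-Zhou \cite{FHYZ} obtained a smooth filling when there are two elliptic points and $M$ lies in a strongly pseudoconvex boundary. The local problem was studied by Huang-Yin \cite{HY} and Fang-Huang \cite{FH}.

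Much less is known globally once hyperbolic points are present. Dolbeault \cite{Dol} took up this case and constructed fillings, as currents, for certain manifolds with special hyperbolic points of index one. To our knowledge, no analogue of the Bedford-Klingenberg theorem has been available for any $n\ge2$. The difficulty is that the leaves change their topology at hyperbolic points and may then become singular. We prove the analogue in the real analytic category, with no condition on the complex points:

\begin{theorem}\label{main}
Let $\cM$ be a Stein manifold of dimension $n+1\ge3$, and let $M\subset\cM$ be a compact connected real analytic submanifold of real dimension $2n$. Assume that
\begin{enumerate}[label=({\bf\Alph*})]
\item $M$ lies in the boundary of a strongly pseudoconvex domain $\Omega\Subset\cM$ of class $C^2$;
\item $M$ is non-minimal at every point that is not a complex point;
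\item $M$ is diffeomorphic to $S^{2n}$.
\end{enumerate}
Then $M$ bounds a unique Levi-flat hypersurface $\wh M\subset\ov\Omega$, and the following holds:
\begin{enumerate}[label=({\bf\Roman*})]
\item $\wh M$ is a real analytic manifold with boundary $M$, and $\wh M\setminus M$ is foliated by closed complex hypersurfaces of $\Omega$;
\item $\wh M$ is diffeomorphic to the closed ball of dimension $2n+1$;
\item $\wh M$ is the hull of holomorphy of $M$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n\ge3$ the proof only needs $M$ to be a homotopy sphere. Hence no exotic sphere of dimension $2n\ge 6$ satisfies {\rm(A)} and {\rm(B)}. Real analyticity is used in an essential way, and we make no claim about boundaries that are merely smooth.
\end{remark}

The hypotheses allow complex points that are far from elliptic:

\begin{example}
Write $z=x+iy\in\CC^n$, and let
$$\Omega=\{(z,w):\ |w|^2+(|x|^2-1)^2+3|y|^2<2\},\qquad M=\p\Omega\cap\{\Im w=0\}.$$
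Then {\rm(A)--(C)} hold. The points $(0,\pm1)$ are hyperbolic of the largest possible index $n$. The remaining complex points form the two spheres $\{|x|=1,\ y=0,\ w=\pm\sqrt2\}$.
\end{example}

Without (C) the filling may be singular, so we fix some terminology. A closed subset $K$ of a complex manifold is a \emph{Levi-flat hypersurface with isolated singularities} if near each $x\in K$ it has the form $\{\Im h=0\}$, where $h$ is holomorphic and $dh\ne0$ except possibly at $x$. We call $h$ a \emph{first integral}. If $dh(x)=0$, we call $x$ a singular point and write $\mu(x)\ge1$ for the Milnor number of $h$ at $x$. The level sets of the first integrals fit together into \emph{leaves}. We say that $M$ \emph{bounds} $\wh M$ if $\wh M=K\cap\ov\Omega$, where $K$ is such a hypersurface in a neighborhood of $\ov\Omega$, $K\cap\p\Omega=M$, and no singular point lies on $M$. Uniqueness is always meant in this class.

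Theorem \ref{main} follows from three results. The first, proved in \S\S2--4, shows that the necessary condition (B) is also sufficient:

\begin{theorem}\label{exist}
Let $\cM$ and $M$ be as in Theorem \ref{main}, but assume only {\rm(A)} and {\rm(B)}. If $n\ge3$, or if $M$ is simply connected, then $M$ bounds a unique Levi-flat hypersurface $\wh M$ with isolated singularities.
\end{theorem}

The second, proved in \S5, controls the singular points:

\begin{theorem}\label{milnor}
Assume {\rm(A)} and {\rm(B)}, and let $M$ be simply connected. Then every leaf $Y$ of $\wh M$ satisfies
$$\sum_{x\in Y,\ x\ {\rm singular}}\mu(x)\ \le\ \frac12\,b_n(M).$$
In particular, $\wh M$ is non-singular whenever $b_n(M)=0$.
\end{theorem}

\begin{example}\label{cone}
Let $M=\{z\in\CC^{n+1}:|z|=1,\ \Im(z_0^2+\dots+z_n^2)=0\}$. Since $M$ is given by $|x+y|=|x-y|=1$, it is diffeomorphic to $S^n\times S^n$. It satisfies {\rm(A)} and {\rm(B)}, and it bounds the cone $\{|z|\le 1,\ x\cdot y=0\}$, whose vertex has $\mu=1=\frac12b_n(M)$. Thus Theorem \ref{milnor} is sharp for every $n\ge 2$.
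\end{example}

The idea behind Theorem \ref{milnor} comes from \cite{FHYZ}. There, the singular points of one leaf are replaced by their Milnor fibers. This gives a Liouville filling of the standard contact sphere with non-zero middle homology, contradicting the Eliashberg-Floer-McDuff theorem \cite{Mc}. In our situation the leaves are no longer bounded by spheres, and they can have middle homology. We therefore make the replacement in the whole hypersurface $\wh M$, which gives a smooth filling $N$ of $M$ itself. Pseudoconvexity makes the vanishing cycles survive in $H_n(N)$, and Poincar\'e-Lefschetz duality takes over the role of contact rigidity.

The third result, proved in \S6, identifies the hull:

\begin{theorem}\label{hull}
Assume {\rm(A)} and {\rm(B)}, and let $M$ be simply connected. Then $\wh M$ is the intersection of all Stein open subsets of $\cM$ that contain $M$.
\end{theorem}

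\section{Local theory: A Levi-flat collar}

From now on we assume (A) and (B). Let $\rho$ be a $C^2$ defining function of $\Omega$ that is strictly plurisubharmonic near $\ov\Omega$, and put $D_s=\{\rho<s\}$. For $|s|$ small, $D_s$ is Stein. We use repeatedly the maximum principle: a strictly plurisubharmonic function has no local maximum on an analytic set of positive dimension. In particular, $\rho$ tends to $s$ along some sequence in each positive dimensional irreducible closed analytic subset of $D_s$.

Since $\p\Omega$ contains no complex hypersurface, the complex points of $M$ are nowhere dense. Near a complex point, $M$ has an equation
\begin{equation}\label{quad}
w=A(z)+B(z,\ov z)+C(\ov z)+O(|z|^3),\qquad (z,w)\in\CC^n\times\CC,
\end{equation}
where $A$ and $C$ are quadratic forms and $B$ is sesquilinear. The point is \emph{non-degenerate} if $B$ is invertible. It has an \emph{elliptic direction} if some complex two-plane through it, transversal to $\{w=0\}$, cuts $M$ in a surface with an elliptic complex point. We need the following result.

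\begin{theorem}[Fang-Huang \cite{FH}]\label{fh}
Let $M\subset\CC^{n+1}$, $n\ge2$, be real analytic of real codimension two and non-minimal at its CR points. Let $p$ be a non-degenerate complex point with an elliptic direction. Then $M\subset\{\Im w=0\}$ in suitable holomorphic coordinates $(z,w)$ centered at $p$.
\end{theorem}

\begin{proposition}\label{collar}
For each $p\in M$ there is a holomorphic germ $h$ at $p$ that is real on $M$, with $h(p)=0$ and $dh(p)\ne0$. It is unique up to composition with an invertible real power series. The hypersurface $\{\Im h=0\}$ is transversal to $\p\Omega$ at $p$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{collar}]
Suppose first that $p$ is not a complex point. Let $X$ be a section of $T^{1,0}M$ with $X(p)\ne0$. The form $\p\rho$ annihilates $T^{1,0}M\oplus T^{0,1}M$, so Cartan's formula gives
\begin{equation}\label{levi}
\p\rho([X,\ov X])=\p\ov\p\rho(X,\ov X)>0.
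\end{equation}
Thus the maximal complex subbundle of $TM$ and $i[X,\ov X]$ span a real analytic distribution of rank $2n-1$. By (B) it has an integral manifold through each point, so it has a real analytic first integral with non-zero differential. This function is CR, and therefore extends to a holomorphic submersion $h$. The $(1,0)$ part of $[X,\ov X]$ is tangent to $\{h=0\}$, so \eqref{levi} gives the transversality.

Now let $p$ be a complex point. In \eqref{quad} we may assume that $d\rho(p)=-d\Re w$. The Hermitian second order terms of the equation $\rho|_M=0$ give $\Re B(v,\ov v)=\p\ov\p\rho(v,\ov v)>0$ for $v\ne0$. Hence $B$ is invertible. As $n\ge2$, there is $v\neq0$ with $C(\ov v)=0$. The plane $\CC v\times\CC$ cuts $M$ in a surface with Bishop invariant zero, so $p$ has an elliptic direction. By Theorem \ref{fh}, there are new coordinates in which $M$ is given by $w=G(z,\ov z)$, with $G$ real and $dG(0)=0$. Take $h=w$, and write $d\rho(p)=-\Re(a\,dw)$. The same second order terms show that $(\Re a)\,\p\ov\p G(0)$ is positive definite. So $\Re a\ne0$, which is the transversality.

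Finally, let $h'$ be another such germ. At the dense set of points that are not complex, $h|_M$ and $h'|_M$ are real CR functions, so both are constant on the integral manifolds above. Since $M$ is generic there, $dh\wedge dh'\equiv0$. Thus $h'=\gamma\circ h$ with $\gamma$ invertible. As $h|_M$ is not constant, $\gamma$ is real on a real segment ending at $0$, and so has real coefficients.
\end{proof}

The germs $\{\Im h=0\}$ patch together along $M$. For some small $\delta>0$ we obtain a non-singular closed Levi-flat hypersurface
$$\Sigma\subset\{|\rho|<\delta\},\qquad \Sigma\cap\p\Omega=M,$$
on which $\rho$ is a proper submersion onto $(-\delta,\delta)$. We call $\Sigma$ the collar. It is homotopy equivalent to $M$, as is $\Sigma\cap\{|\rho|<s\}$ for $0<s<\delta$.

\begin{lemma}\label{cont}
Let $K$ and $K'$ be Levi-flat hypersurfaces with isolated singularities, possibly empty, near a point $y$. Let $\rho$ be strictly plurisubharmonic near $y$. If $K$ and $K'$ agree on $\{\rho>\rho(y)\}$, then they agree near $y$.
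\end{lemma}

\begin{proof}[Proof of Lemma \ref{cont}]
Suppose that $y\in K$, and let $h$ be a first integral with $h(y)=0$. Since $n\geq 2$, the fibers $\{h=t\}$ in a Milnor ball are irreducible for $|t|$ small \cite{Mi2}. The zero fiber meets $\{\rho>\rho(y)\}$ by the maximum principle. So do the nearby fibers, because $h$ is an open map. For small real $t$, an open piece of $\{h=t\}$ thus lies in the closed real analytic set $K'$, and hence the whole fiber does. This shows that $K\subset K'$ near $y$. The other inclusion follows by symmetry.
\end{proof}

The uniqueness in Theorem \ref{exist} follows. Two fillings agree near $\p\Omega$ by Proposition \ref{collar}. If they were different, we could maximize $\rho$ on the closure of their symmetric difference and contradict Lemma \ref{cont}.

\section{Extension: The simply connected case}

In this section $M$ is simply connected. We use two classical extension theorems, both valid because $n\ge2$.

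\begin{itemize}
\item[(R)] Every closed complex hypersurface of the shell $\{|\rho|<\delta\}$ is the intersection of the shell with a closed complex hypersurface of $D_\delta$. (See \cite{Ro,ST}, and also \cite{HL}.)
\item[(H)] Let $-\delta\le s'<s\le\delta$, and let $Y$ be a closed normal complex hypersurface of $D_s$. Then every holomorphic section over $Y\cap\{\rho>s'\}$ of a line bundle on $Y$ extends uniquely to $Y$. (See \cite[Chapter I]{BS}.) In particular, if $Y$ is connected, so is $Y\cap\{\rho>s'\}$.
\end{itemize}

The Levi foliation of $\Sigma$ is real analytic of codimension one, and $\Sigma$ is simply connected. We co-orient the foliation, and use only first integrals that increase in the chosen direction. By Haefliger's theorem \cite{Ha}, a closed transversal of a real analytic codimension one foliation is never null-homotopic. So there are no closed transversals, and a leaf meets each transversal arc at most once. Consequently, every leaf $L$ is closed in the shell and has trivial holonomy. Continuing a first integral along $L$, we get a holomorphic submersion $h$ on a neighborhood $V$ of $L$ such that
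$$V\cap L=\{h=0\},\qquad V\cap\Sigma=\{\Im h=0\}.$$

Let $W_L\subset D_\delta$ be the extension of $L$ given by (R). Its singular set is a compact analytic subset of a Stein manifold, and so is finite. By Serre's criterion, $W_L$ is normal.

\begin{lemma}\label{ext}
There are a neighborhood $U$ of $W_L\cap D_{\delta/4}$ in $D_{\delta/4}$ and a holomorphic function $h:U\to\{|t|<\e\}$ with the following properties. It agrees with the function above on $U\cap\{\rho>-\delta/4\}\subset V$, it vanishes on $W_L$, it has finitely many critical points, and preimages of compact sets are closed in $D_{\delta/4}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ext}]
Write $W=W_L$, and let $\cI$ be its ideal sheaf. The function $h$ defines a nowhere zero section of $\cI/\cI^2$ over $L$. Applying (H) to this section and to its inverse, we extend it to a nowhere zero section over $W$. By Cartan's Theorem B, the extension lifts to some $g\in H^0(D_\delta,\cI)$. Then $g$ generates $\cI$ at every point of $W$.

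Put $D=D_{\delta/2}$ and $S=\{|\rho|<\delta/2\}$. Choose a neighborhood $U_0\Subset D_\delta$ of $W\cap\ov D$ such that $\ov{U_0}\cap\ov S\subset V$ and $g$ has no zeros in $\ov{U_0}\setminus W$. Let $U_1=U_0\cap D\cap\{|g|<\e_1\}$. If $\e_1$ is small, the fibers $Y_c=U_1\cap\{g=c\}$ are closed in $D$, and they are smooth for $c\ne0$. By (H), $h$ extends holomorphically from $Y_c\cap S$ to $Y_c$. By the maximum principle, these extensions are uniformly bounded.

We claim that the resulting function is holomorphic on $U_1\setminus W$. Take a product chart $(c,\zeta)\in\Delta\times P$, where $P$ is a polydisc. Suppose that the function is jointly holomorphic on $\Delta\times P'$ for some open $P'\subset P$. Then its Taylor coefficients in $\zeta$ at a point of $P'$ are holomorphic in $c$. By the Cauchy estimates, joint holomorphy spreads to $\Delta\times P$. Thus the set of points of $Y_c$ near which the function is holomorphic is open and closed in $Y_c$. It contains $Y_c\cap S$, which meets every component of $Y_c$. This proves the claim.

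By Riemann's theorem, $h$ extends to $U_1$. The identity theorem on $W$ shows first that $h$ vanishes on $W\cap D$, and then that $h/g=1$ there. So we can choose $\e_2<\e_1$ with $|h/g-1|<1/2$ on $U_1\cap\ov{D_{\delta/4}}\cap\{|g|\le\e_2\}$. Let
$$U=U_1\cap D_{\delta/4}\cap\{|g|<\e_2,\ |h|<\e\},\qquad \e<\e_2/2.$$
Then preimages of compact sets are closed in $D_{\delta/4}$. Each component of the critical set of $h$ lies in one level set and avoids $S$. It is therefore compact, and so is a point. After decreasing $\e$, only finitely many such points remain.
\end{proof}

\begin{proposition}\label{simple}
The set $K=D_{\delta/8}\cap\bigcup_LW_L$ is a closed Levi-flat hypersurface with isolated singularities in $D_{\delta/8}$, and it agrees with $\Sigma$ on $\{|\rho|<\delta/8\}$. Its leaves are closed normal hypersurfaces. There is a continuous function $\Phi:K\to\RR$ that locally has the form $\varphi\circ h$, where $h$ is a first integral and $\varphi$ is smooth with $\varphi'>0$.
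\end{proposition}

\begin{proof}[Proof of Proposition \ref{simple}]
Let $(U,h)$ be as in Lemma \ref{ext}. We first show that
\begin{equation}\label{loc}
U\cap\textstyle\bigcup_{L'}W_{L'}=\{\Im h=0\}.
\end{equation}
An irreducible component of a real level set of $h$ is closed in $D_{\delta/4}$. It therefore reaches the shell, where it contains an open piece of some leaf $L'$, and so it lies in $W_{L'}$. Conversely, let $x\in U\cap W_{L'}$. The set $W_{L'}\cap\{h=h(x)\}$ is closed in $D_{\delta/4}$ and has dimension at least $n-1\ge1$ at $x$. It too reaches the shell, where it lies in $\Sigma$. Hence $h(x)$ is real.

Cover the compact set $\Sigma\cap\{\rho=\delta/8\}$ by finitely many sets $\{|h_i|<\e_i/2\}\subset U_i$ given by Lemma \ref{ext}. A component of $W_L\cap D_{\delta/4}$ that meets $D_{\delta/8}$ also meets $\{\rho=\delta/8\}$. Being irreducible, it lies in a level set $\{h_i=t\}$ with $|t|<\e_i/2$. Thus $K$ is the union of the finitely many closed sets $D_{\delta/8}\cap\{\Im h_i=0,\ |h_i|\le\e_i/2\}$. Together with \eqref{loc}, this proves the first two statements.

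Let $x\in K\cap U_i\cap U_j$. The leaf through $x$ lies in $U_i\cap U_j$ and reaches the collar, where $h_j=\gamma\circ h_i$ for a real power series $\gamma$ with $\gamma'>0$. By the identity theorem, this relation holds along the whole leaf. Choose smooth functions $\psi_i\ge0$ with compact support in $(-\e_i,\e_i)$ that are positive on $[-\e_i/2,\e_i/2]$. On $K$, put
$$\beta=\sum\nolimits_i\psi_i(h_i)\,dh_i,$$
each term being extended by zero. Near any leaf, $\beta=a(h)\,dh$ with $h$ one of the $h_i$ and $a$ smooth and positive.

The collar $\Sigma\cap\{|\rho|<\delta/8\}$ is simply connected, so $\beta=d\Phi$ there. By (H), each leaf of $K$ meets this collar in a non-empty connected set. Thus $\Phi$ extends uniquely to a function on $K$ that is constant on leaves. Given $x\in K$, join it to the collar by a path in its leaf, and cover the path by finitely many Milnor balls. The nearby fibers of $h$ are connected in each ball. Hence $\Phi=\varphi\circ h$ near $x$, with $\varphi'=a$.
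\end{proof}

This proves Theorem \ref{exist} for simply connected $M$, with $\wh M=K\cap\ov\Omega$.

\section{Extension: Arbitrary topology when $n\ge3$}

For general $M$ the leaves of $\Sigma$ need not be closed, and (R) does not apply. We extend $\Sigma$ across the level sets of $\rho$ instead. The strategy of extending the foliation first, and then comparing its singular set with the Levi-flat hypersurface, is borrowed from Lins Neto \cite{LN}. This section is not needed for Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{exist} for $n\ge3$]
The germs of Proposition \ref{collar} define a holomorphic foliation on a connected neighborhood $U$ of $M$. We decrease $\delta$ so that $\Sigma\subset U$. Let $\pi:X\to\cM$ be the envelope of holomorphy of $U$. It is a Stein manifold containing $U$, and $\pi$ is locally biholomorphic \cite{Ros}. Every meromorphic function on $U$ extends to $X$ \cite{KS}.

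The foliation on $U$ is defined by the meromorphic form $dh/dh(\xi)$, where $\xi$ is a holomorphic vector field on $\cM$ not tangent to it. The values of this form on global vector fields extend to $X$. So the foliation extends to a foliation $\cF$ on $X$, whose singular set $Z$ has codimension at least two. We write $\rho$ also for $\rho\circ\pi$.

Consider pairs $(c,K)$ with $-\infty\le c\le-\delta$, where $K\subset\{c<\rho<\delta\}\subset X$ is a Levi-flat hypersurface with isolated singularities such that
\begin{itemize}
\item the first integrals of $K$ define $\cF$;
\item $\rho:K\to(c,\delta)$ is proper, and $K\cap\{\rho>-\delta\}=\Sigma$.
\end{itemize}
The pair $(-\delta,\Sigma)$ qualifies. Unions of chains also qualify, so there is a pair that is maximal under extension. Suppose that $c>-\infty$ for this pair.

\smallskip\noindent{\it Step 1: $K\cap\{\rho\le0\}$ is relatively compact in $X$.} In local coordinates, let $P_q$ be the Levi polynomial of $\rho$ at $q$. Locally uniformly in $q$, for some $\e>0$ we have
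\begin{equation}\label{poly}
\rho(z)\ge\rho(q)+2\Re P_q(z)+\e|z-q|^2.
\end{equation}
Let $\psi$ be a strictly plurisubharmonic exhaustion of $X$, and let $c<c'<0$. Take a point $x$ at which $\psi$ is maximal on the compact set $K\cap\{c'\le\rho\le0\}$. The leaf through $x$ meets $\{P_x=0\}$ in a germ of positive dimension, on which $\rho\ge\rho(x)$. If $\rho(x)<0$, this contradicts the maximum principle for $\psi$. Hence $x\in M$, and $\psi\le\max_M\psi$ on $K\cap\{\rho\le 0\}$.

\smallskip
Now fix $p\in\ov K$ with $\rho(p)=c$. Let $B$ be a small coordinate ball of radius $r$ centered at $p$.

\smallskip\noindent{\it Step 2: $Z$ has codimension at least three at $p$.} Otherwise $p$ lies on a component $Z_0$ of $Z$ of dimension $n-1$. For $q\in K$ near $p$, put $\phi_q=\rho-\rho(q)-\e|z-q|^2$. We take $\e$ so small that $\phi_q$ is strictly plurisubharmonic. The set
$$E_q=K\cap\ov B\cap\big(Z_0+(q-p)\big)\cap\{\phi_q\ge0\}$$
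is compact and contains $q$. At each point of $E_q\cap B$, the leaf of $K$ meets the translate of $Z_0$ in dimension at least $n-2\ge1$. So $\phi_q|_{E_q}$ attains its maximum on $\p B$. Letting $q\to p$, we find a point of $Z_0\cap\ov K\cap\p B$ at which $\rho\ge c+\e r^2$. This point lies in $K$. But $Z$ has dimension at most zero at points of $K$, a contradiction.

\smallskip\noindent{\it Step 3: $K$ extends near $p$.} By Malgrange's theorem \cite{Ma}, an integrable holomorphic $1$-form whose zero set has codimension at least three is a unit times an exact form. So near $p$, $\cF$ is defined by a function $h$ with $h(p)=0$ whose critical set has codimension at least three. We shrink $B$ so that $h$ is defined near $\ov B$.

Let $h'$ be a first integral of $K$ at some $x\in K\cap\ov B$. Its local fibers are connected, so $h=\gamma\circ h'$. Here $\gamma$ is invertible, because $dh$ does not vanish on a hypersurface. Thus, near $x$, $K=h^{-1}(T_x)$ for a smooth real analytic arc $T_x$ through $h(x)$. In particular, in each level set of $h$ within $\{\rho>c\}$, the points of $K$ form an open and closed subset.

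For $q$ near $p$, let $Y_q=\ov B\cap\{h=h(q),\ P_q=0\}$. The germ of $Y_p$ is defined by two equations in $\CC^{n+1}$, and $n+1\ge4$. Its link $\Lambda=Y_p\cap\p B$ is therefore connected for small $r$ \cite{Hm}. By \eqref{poly}, $\Lambda\subset\{\rho>c\}$. Put $T_x=\emptyset$ for $x\in\Lambda\setminus K$. The germ $T_x$ at $0$ is locally constant in $x\in\Lambda$, so it is a fixed germ $T$. Thus $K=h^{-1}(T)$ near $\Lambda$.

Let $q$ be near $p$ with $\rho(q)>c$. By \eqref{poly}, $Y_q\subset\{\rho>c\}$. A component of $Y_q$ through $q$ reaches $\p B$, and does so near $\Lambda$. Hence $q\in K$ if and only if $h(q)\in T$. Since $p\in\ov K$, the germ $T$ is not empty, and we may arrange that $T=\RR$. Then
$$K=\{\Im h=0\}\cap\{\rho>c\}\quad\text{near }p.$$
A critical curve of $h$ through $p$ would lie in $\{h=0\}$ and enter $\{\rho>c\}$, giving non-isolated singular points of $K$. So $\{\Im h=0\}$ is a Levi-flat hypersurface with isolated singularities that extends $K$ near $p$.

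\smallskip\noindent{\it Step 4: Conclusion.} By Lemma \ref{cont}, these local extensions agree near their common points on $\{\rho=c\}$, and they meet $\{\rho=c\}$ only at points of $\ov K$. They therefore patch together near the compact set $\ov K\cap\{\rho=c\}$. For small $\eta>0$ we obtain a larger pair $(c-\eta,K')$, a contradiction. Hence $c=-\infty$. Since $\rho$ is bounded below, $K\cap\{\rho\le0\}$ is compact.

It remains to see that $\pi$ is injective on $K\cap\{\rho\le0\}$. Since $\pi$ is locally injective, the set of pairs of distinct points of $K\cap\{\rho\le0\}$ with the same image is compact. If it is not empty, choose a pair at which $\rho$ is maximal. This value is negative, because $\pi$ is injective on $M$. The images of the two leaves meet in dimension at least $n-1$, which contradicts the maximum principle. So $M$ bounds $\wh M=\pi(K)\cap\ov\Omega$.
\end{proof}

\begin{remark}
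We do not prove Theorem \ref{exist} for $n=2$ and arbitrary $M$. That case would imply that $\CC P^2$ contains no real analytic Levi-flat hypersurface. Indeed, the link of the cone over such a hypersurface satisfies {\rm(A)} and {\rm(B)}, and by Lemma \ref{cont} its filling would be the cone. A first integral at the vertex would vanish on every line of the cone, which is impossible. For $n\ge3$ the same argument recovers the theorem of \cite{LN} on $\CC P^n$.
\end{remark}

\section{Smoothness: Milnor fibers inside a Levi-flat filling}

Let $M$ be simply connected, and let $K$ and $\Phi$ be as in Proposition \ref{simple}. Let $x_1,\dots,x_m$ be the singular points of $K$, where $m=0$ is allowed. Homology has rational coefficients unless stated otherwise.

We first remove the degeneracy of the complex points by moving the boundary inside the collar. The function $\Phi$ is a submersion on $\Sigma$ near $M$. By transversality, there is a smooth strictly plurisubharmonic function $\rho'$, close to $\rho$ in the $C^2$ topology, with the following property: the restriction of $\Phi$ to $M'=\Sigma\cap\{\rho'=0\}$ is a Morse function, and every $\Phi(x_j)$ is a regular value of it. The hypersurface $M'$ is isotopic to $M$ in $\Sigma$. Put
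$$K'=K\cap\{\rho'\le0\},\qquad K'_a=K'\cap\{\Phi=a\}.$$

Let $q$ be a critical point of $\Phi|_{M'}$. Use coordinates $(z,t)\in\CC^n\times\RR$ on $\Sigma$ centered at $q$, where $t=\Phi-\Phi(q)$ and $z$ is holomorphic along the leaves. Then
\begin{equation}\label{model}
K'=\{t\ge G(z)\}\quad\text{or}\quad K'=\{-t\ge G(z)\},\qquad dG(0)=0.
\end{equation}
The Hessian of $G$ at $0$ is a positive multiple of the Hessian of $\rho'$ on the leaf. Since $\rho'$ is strictly plurisubharmonic, \emph{the Morse index of $G$ is at most $n$}.

Next we replace the singular points by Milnor fibers. Choose small disjoint Milnor balls $B_j$ about the $x_j$, with first integrals $h_j$ such that $\Phi=\varphi_j\circ h_j$ on $K\cap B_j$. Let $\chi_j$ be a smooth function with compact support in the interior of $B_j$, equal to $1$ near $x_j$. For small $\eta>0$, let $N$ be obtained from $K'$ by replacing each $K\cap B_j$ with
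$$\{\Im h_j=\eta\chi_j\}\cap B_j.$$
On this piece we define $\Phi=\varphi_j(\Re h_j)$.

The map $(\Re h_j,\ \Im h_j-\eta\chi_j)$ is a submersion along the new piece. Where $\chi_j\equiv1$, this holds because the new piece avoids $x_j$. Elsewhere it holds because $\eta$ is small. Hence $N$ is a compact smooth $(2n+1)$-manifold with boundary $M'$, and $\Phi$ is a smooth function on $N$ without critical points. The functions $\Im h$ co-orient $N$ in $\cM$, so $N$ is orientable. Write $N_a=N\cap\{\Phi=a\}$.

\begin{lemma}\label{cells}
For each regular value $a$ of $\Phi|_{M'}$, the manifold $N$ is obtained from $N_a$, up to homotopy, by attaching cells of dimension at most $n$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item $N$ has the homotopy type of a CW complex of dimension at most $n$;
\item $H_n(N_a)\to H_n(N)$ is injective;
\item $b_n(M)=2b_n(N)$.
\end{enumerate}
\end{lemma}

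\begin{proof}[Proof of Lemma \ref{cells}]
We apply Morse theory on manifolds with boundary \cite{JR} to $\Phi$ on $\{\Phi\ge a\}$. There are no interior critical points. As $\Phi$ increases past a boundary critical point of the first kind in \eqref{model}, a cell of dimension equal to the index of $G$ is attached. At a point of the second kind, the homotopy type of the sublevel set does not change. The same argument applies to $-\Phi$ on $\{\Phi\le a\}$, with the two kinds exchanged. This proves the first statement.

Taking $a<\min\Phi$ gives (i). Since $H_{n+1}(N,N_a)=0$, we have (ii). By (i) and duality, $H_{n+1}(N)=0$ and $H_n(N,M')\cong H^{n+1}(N)=0$, while $H_{n+1}(N,M')\cong H^n(N)$. The sequence of the pair becomes
$$0\to H^n(N)\to H_n(M')\to H_n(N)\to0,$$
which gives (iii).
\end{proof}

\begin{lemma}\label{inject}
Let $a_0$ be one of the values $\Phi(x_j)$, and let $a\ne a_0$ be close to $a_0$. Then
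$$b_n(K'_a)\ge\sum_{\Phi(x_j)=a_0}\mu(x_j).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{inject}]
Let $\mathcal B$ be the union of the balls $B_j$ with $\Phi(x_j)=a_0$, and put $F=K'_a\cap\mathcal B$. By \cite{Mi2}, $F$ is a disjoint union of Milnor fibers, each homotopy equivalent to a bouquet of $\mu(x_j)$ spheres of dimension $n$. Moreover, $K'_{a_0}\cap\mathcal B$ is a disjoint union of cones.

The value $a_0$ is regular for $\Phi|_{M'}$. By Ehresmann's theorem, $K'_a$ and $K'_{a_0}$ are diffeomorphic outside the interior of $\mathcal B$. Excision gives
$$H_{n+1}(K'_a,F)\cong H_{n+1}(K'_{a_0},K'_{a_0}\cap\mathcal B)\cong H_{n+1}(K'_{a_0}).$$
The space $K'_{a_0}$ is homotopy equivalent to its interior, which is a Stein space of dimension $n$. So the last group vanishes \cite{Na}, and $H_n(F)\to H_n(K'_a)$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{milnor}]
Let $Y$ be a leaf containing a singular point, and let $a_0$ be the value of $\Phi$ on $Y$. Fix $a$ as in Lemma \ref{inject}. It is a regular value of $\Phi|_{M'}$ and differs from every $\Phi(x_j)$. Thus $K'_a$ is a compact smooth manifold with boundary. If $\eta$ is small enough, $N_a$ is a small perturbation of $K'_a$, and so is diffeomorphic to it. Lemmas \ref{cells} and \ref{inject} now give
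$$\sum_{x_j\in Y}\mu(x_j)\le b_n(K'_a)=b_n(N_a)\le b_n(N)=\tfrac12b_n(M).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{hull} and completion of the proof of Theorem \ref{main}}

The Stein neighborhoods below are built as in Forstneri\v c-Laurent-Thi\'ebaut \cite{FL} and \cite{FHYZ}, from a defining function that is almost pluriharmonic.

\begin{proof}[Proof of Theorem \ref{hull}]
Let $\mathcal U$ be a Stein open set containing $M$, embedded as a closed submanifold of some $\CC^k$. It contains $\Sigma\cap\{|\rho|<s\}$ for some $0<s<\delta/8$. Let $Y$ be a leaf of $K\cap D_s$. By (H), the inclusion $Y\cap\{\rho>-s\}\to\mathcal U\subset\CC^k$ extends holomorphically to $Y$. By the identity theorem, the extension takes values in $\mathcal U$, and its composition with $\mathcal U\subset\cM$ is the inclusion of $Y$. Hence $\wh M\subset\mathcal U$.

It remains to find Stein neighborhoods shrinking to $\wh M$. Cover $\wh M$ by finitely many open sets with first integrals $h_j=t_j+is_j$ such that $\Phi=\varphi_j(t_j)$ on $K$. Put
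$$v_j=\Im\sum_{k=0}^3\frac{\varphi_j^{(k)}(t_j)}{k!}(is_j)^k=\varphi_j'(t_j)s_j-\frac16\varphi_j'''(t_j)s_j^3.$$
Then $\p\ov\p v_j=O(|s_j|^3)$. On an overlap, the two sums are smooth functions of $h_j$. They agree for $s_j=0$, and their $\ov\p$-derivatives are $O(|s_j|^3)$. Their difference is therefore $s_j^4$ times a smooth function.

Patch the $v_j$ together by a partition of unity. We get a smooth function $v$ near $\wh M$ with zero set $K$, such that $|v|$ is locally comparable to $|s_j|$ and $\p\ov\p v=O(v^2)$. For small $\e>0$, the set
$$\mathcal U_\e=\{\rho<\e,\ |v|<\e(1-\rho)\}$$
is relatively compact in the domain of $v$. Near its closure $\p\ov\p v=O(\e^2)$, so the functions $\pm v+\e(\rho-1)$ are strictly plurisubharmonic there. Thus $\mathcal U_\e$ is a pseudoconvex open subset of a Stein manifold, and hence is Stein. These sets contain $\wh M$, and their intersection is $\wh M$.
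\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sphere $M$ is simply connected and has $b_n(M)=0$. By Theorems \ref{exist} and \ref{milnor}, it bounds a unique $\wh M$, and $\wh M$ has no singular points. Near $M$, the set $\wh M$ is one side of the real analytic hypersurface $M\subset\Sigma$. With Proposition \ref{simple}, this gives (I). Theorem \ref{hull} gives (III).

For (II), note that $N=K'$ is now diffeomorphic to $\wh M$. We may choose $\rho'$ so that $\rho'|_N$ is a Morse function. At a critical point, its Hessian has at least $n$ positive eigenvalues along the leaf, so the index is at most $n+1$. Thus $N$ is obtained from $M'$ by attaching cells of dimension at least $n\ge2$. It follows that $N$ is connected and simply connected.

By Lemma \ref{cells}(i) and duality, $H_k(N,M';\mathbb Z)\cong H^{2n+1-k}(N;\mathbb Z)=0$ for $k\le n$. So $H_k(M';\mathbb Z)\to H_k(N;\mathbb Z)$ is onto for $k\le n$, and $H_k(N;\mathbb Z)=0$ for $1\le k\le n$. The higher homology groups vanish by Lemma \ref{cells}(i). Hence $N$ is contractible.

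A compact contractible manifold of dimension at least six with simply connected boundary is diffeomorphic to a ball. The same is true in dimension five when the boundary is diffeomorphic to $S^4$. (See \cite[\S9]{Mi1}.) This proves (II), and completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
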